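# A plate over a three-dimensional viscous fluid: global weak solutions and the sharp dimension of the contact set

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the three-dimensional incompressible Navier–Stokes equations between a rigid wall and an elastic plate, with no-slip conditions. For arbitrary finite-energy data, weak solutions were known to exist only until the plate touches the wall. We construct global weak solutions for all such data, with or without structural damping. With damping, we prove that the space-time contact set has parabolic Hausdorff dimension at most $2/3$. Thus the plate is strictly separated from the wall outside a closed set of times of dimension at most $1/3$. Both numbers are optimal for the natural energy class of external loads. In particular, such loads can produce contact from smooth data in three dimensions, although they cannot in two.

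## 1. Introduction

Let $\mathbb T^2=\mathbb R^2/\mathbb Z^2$. The fluid fills $\Omega(t)=\{(x,z):x\in\mathbb T^2,\ 0<z<\eta(x,t)\}$. The operators $\nabla,\Delta,\operatorname{div}$ act on $x$ only. We write $D=(\nabla,\partial_z)$ and $u=(u',u_3)$. The system is

$$
\begin{aligned}
&u_t+(u\cdot D)u-(\Delta+\partial_z^2)u+Dp=f,\qquad D\cdot u=0\quad\text{in }\Omega(t),\\
&u|_{z=0}=0,\qquad u|_{z=\eta}=\eta_t\mathbf e_3,\\
&\eta_{tt}-\nu\Delta\eta_t+\Delta^2\eta=g+(p-\partial_zu_3+\nabla\eta\cdot\nabla u_3)|_{z=\eta},
\end{aligned}\tag{1.1}
$$

with $\nu\ge0$. On bounded time intervals the data and loads satisfy

$$
\eta_0\in H^2,\quad \min\eta_0>0,\quad \eta_1\in L^2,\quad u_0\in L^2,\quad f\in L^1_tL^2,\quad g\in L^2_tH^{-1}.\tag{1.2}
$$

Put $E=\frac12(\|u\|_{L^2(\Omega)}^2+\|\eta_t\|_2^2+\|\Delta\eta\|_2^2)$. For $\nu>0$, (1.2) is the natural class for the energy inequality

$$
E(t)+\int_0^t\big(\|Du\|_{L^2(\Omega)}^2+\nu\|\nabla\eta_t\|_2^2\big)\le E_0+\int_0^t\Big(\int_\Omega f\cdot u+\langle g,\eta_t\rangle\Big).\tag{1.3}
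$$

The *contact set* is $\Sigma=\{(x,t):\eta(x,t)=0\}$.

### 1.1 Previous results

In two dimensions, Grandmont and Hillairet [10] proved that a damped beam never touches the wall. Liu [12] recently proved the same without damping. Earlier, Casanova, Grandmont and Hillairet [7] had constructed global weak solutions for the undamped beam in a formulation allowing contact. Breit and Roy [3] gave a conditional no-contact theorem and asked for a three-dimensional version.

In three dimensions, weak solutions exist until the first contact [8, 9, 11]. The best results on contact are due to Bukal, Kukavica, Li and Muha.

- In [4] they bound $\int\eta^{-1}$ and exclude contact, assuming $u\in H^1_tL^2$ and $\eta\in L^\infty_tH^{10/3}\cap H^1_tH^1$.
- In [5] they obtain global weak solutions when the energy is small relative to the squared mean height.

For compressible fluids, Trifunović [16] constructed global solutions with $\log\eta(t)\in L^1$. With Navier slip in two dimensions, Tawri and Ward [15] proved finite-time contact.

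### 1.2 Weak solutions

For $0\le h\in H^2(\mathbb T^2)$, let $K(h)$ consist of the divergence-free fields in $H^1(\{z<h\})$ that vanish for $z<0$ and are vertical on $z=h$. We extend these fields to $z>h$ as constants in $z$. The pairing
$$\langle u,\Phi\rangle_h=\int_{\{0<z<h+1\}}u\cdot\Phi$$
is then the sum of the fluid and plate $L^2$ products.

A *test field* for $\eta$ is a smooth divergence-free $\Phi(x,z,t)$ that vanishes for $z\le0$ and at $t=T$, and equals $\phi(x,t)\mathbf e_3$ near $\{z\ge\eta\}$. As in [7], this forces $\phi=0$ near $\Sigma$. Set
$$
\mathcal F(\Phi)=\int_\Omega\big(u\cdot\Phi_t+(u\otimes u-Du):D\Phi+f\cdot\Phi\big)+\int_{\mathbb T^2}\big(\eta_t\phi_t+(\nu\eta_t-\Delta\eta)\Delta\phi\big)+\langle g,\phi\rangle .
$$
A *weak solution* on $[0,T]$ is a pair $(u,\eta)$ with $\eta\ge0$, $\eta(0)=\eta_0$, $E\in L^\infty$, $Du\in L^2_tL^2(\Omega)$, and $u(t)\in K(\eta(t))$ with top value $\eta_t\mathbf e_3$, such that
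$$
\int_0^T\mathcal F(\Phi)\,dt=-\int_{\Omega(0)}u_0\cdot\Phi(0)-\int\eta_1\phi(0)\tag{1.4}
$$
for every test field. The weak solutions of [4] are of this kind. Conversely, Lemma 2.3 recovers the usual coupled test functions on contact-free intervals when $\nabla\eta_t\in L^2$.

The *$\alpha$-system*, for $0\le\alpha\le1$, is (1.1) with $g$ replaced by $g+\alpha\eta^{-3}$. A weak solution of it has *size at most $A$* if
$$
\nu+\int(\eta_0+\eta_0^{-1})+\operatorname*{ess\,sup}_t\Big(E+\alpha\!\int\eta^{-2}\Big)+\int_0^T\big(\|Du\|_{L^2(\Omega)}^2+\|\nabla\eta_t\|_2^2+\|f\|_2+\|g\|_{H^{-1}}^2\big)\le A .
$$
For $\nu>0$, the energy inequality bounds the size in terms of the data.

A weak solution of (1.1) is *admissible* if $\eta$ is the uniform limit of the heights of contact-free weak solutions of $\alpha_n$-systems, with $\alpha_n\to0$ and uniformly bounded size. The data and loads may depend on $n$, and $\alpha_n=0$ is allowed.

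### 1.3 New results

**Theorem A (distance estimate).** *Let $\nu\ge0$. Every weak solution of size at most $A$ with no contact on $[0,T)$ satisfies*
$$
\sup_{0\le t\le T}\int_{\mathbb T^2}\frac{dx}{\eta(x,t)}+\int_0^T\|\nabla^3\eta\|_2^2\,dt\le C(A).\tag{1.5}
$$
*There is no contact at time $T$ unless $\|\eta(t)\|_{H^3}\to\infty$ as $t\uparrow T$.*

For $\nu>0$, the estimate therefore holds for every weak solution satisfying (1.3), with no further assumption. For all $\nu\geq0$, Theorem A contains the main theorem of [4]: it drops the hypothesis on $u$ and lowers $H^{10/3}$ to $H^3$.

Let $\dim_{\rm par}$ denote Hausdorff dimension for the metric $|x-y|+|t-s|^{1/2}$.

**Theorem B (main theorem).** *Let $\nu>0$.*

1. *For all data and loads (1.2) there is a weak solution on $[0,\infty)$ that satisfies (1.3) for a.e. $t$ and is admissible on every $[0,T]$.*
2. *Every admissible solution satisfies (1.5) and*
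$$\dim_{\rm par}\Sigma\le\tfrac23 .$$
*Hence the contact times form a closed set of Hausdorff dimension at most $1/3$, and each time slice of $\Sigma$ has dimension at most $2/3$.*
3. *If $f=g=0$, the solution in part 1 satisfies $E(t)\le C/t$ and has no contact after a finite time.*

**Theorem C (contact occurs, and the bound is sharp).** *Let $\nu\ge0$, and let $\mathcal T\subset(0,T)$ be a nonempty compact set of upper box dimension less than $1/3$. There is an admissible solution with smooth initial data and loads as in (1.2), satisfying the energy equality, such that $\Sigma=\{0\}\times\mathcal T$.*

*One can arrange either of the following in addition:*

- *$\eta\in L^\infty_tH^s$ for a prescribed $s<3$;*
- *if $\mathcal T$ is a single time, $f,g\in L^q_tL^2$ for all $q<6/5$.*

Self-similar Cantor sets $\mathcal T$ show that $2/3$ and $1/3$ cannot be lowered. The space $H^3$ in Theorem A is also optimal in the Sobolev scale. The phenomenon is three-dimensional. For solutions independent of $x_2$, (1.5) excludes contact, because a nonnegative $H^2(\mathbb T)$ function is $O(|x_1-a|^{3/2})$ near a zero $a$.

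**Theorem D (undamped plate).** *Let $\nu=0$, and assume (1.2) with $g\in L^2_{\rm loc}([0,\infty);L^2)$. There is a weak solution on $[0,\infty)$ satisfying (1.3), with $\log\eta(t)\in L^1$ for every $t$. In particular, the contact set has zero area at every time.*

Two questions remain open. We do not decide whether $\Sigma$ can be nonempty when $g\in L^2_tL^2$, in particular without forcing. For $\nu=0$, we prove (1.5) only under the assumption $\nabla\eta_t\in L^2$.

**Method and credits.** The lubrication test field comes from [10, 4], and $\int\eta^{-1}$ is the Bernis–Friedman entropy [1]. We reorganize the fluid errors so that the height enters through $|\nabla^2\eta|+|\nabla\eta|^2/\eta$, which the energy controls in $L^2$. We then localize the entropy balance to discs that may be exponentially smaller than the parabolic scale. Localization loses only the square root of a logarithm, which permits an iteration on $\log(1/\eta)$. The final covering argument is that of [6]. The construction uses Piola-transformed bases, as in [11], and a repulsive potential, as is common for thin films [2]. Theorem C is in the spirit of Starovoitov's forced rigid-body collision [14].

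## 2. Preliminaries

Implicit constants may depend on $A$, but not on $\min\eta$ unless we say so. Discs in $\mathbb T^2$ are denoted $B_r$. The mean of $\eta$ is conserved. Agmon's inequality and the energy bound give
$$
\eta\lesssim1,\qquad \|\eta(t)-\eta(t')\|_\infty\lesssim|t-t'|^{1/2}.\tag{2.1}
$$
Since $\int\phi=0$, we may write $g=\operatorname{div}\mathbf g$ with $\|\mathbf g\|_2\lesssim\|g\|_{H^{-1}}$.

**Lemma 2.1.** *Let $0\le h\in H^2(\mathbb T^2)$ and $r\le1/8$.*

(a) $\sup_{B_r}h\le3\inf_{B_r}h+Cr\|\nabla^2h\|_{L^2(B_{2r})}$.

(b) *If $h>0$ and $1<p<\infty$, then*
$$\big\||\nabla h|^2/h\big\|_{L^p(B_r)}\lesssim\|\nabla^2h\|_{L^p(B_{2r})}+r^{-2}\|h\|_{L^p(B_r)},\qquad \big\||\nabla h|^2/h\big\|_{L^p(\mathbb T^2)}\lesssim\|\nabla^2h\|_{L^p(\mathbb T^2)}.$$

(c) *If $F\in H^1(B_R)$ and $r\le R/2$, then*
$$\|F\|_{L^2(B_r)}\lesssim r\sqrt{\log(R/r)}\,\big(\|\nabla F\|_{L^2(B_R)}+R^{-1}\|F\|_{L^2(B_R)}\big).$$

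(d) *If $h\in H^3$ and $1/h\in L^1$, then $\min h>0$.*

*Proof.* (a) There is an affine function $l$ with $h\le l\le h+Cr\|\nabla^2h\|_{L^2(B_{2r})}$ on $B_{2r}$. Since $l\ge0$ there, $\sup_{B_r}l\le3\inf_{B_r}l$.

(b) This is a Glaeser inequality with a maximal function; compare [13]. Let $M_i$ be the one-dimensional maximal function of $1_{B_{2r}}\partial_i^2h$ in direction $i$. Taylor's formula and $h\geq0$ give $|\partial_ih|\le h/s+CsM_i$ on $B_r$ for $0<s\le r$. Optimizing gives $|\partial_ih|^2/h\lesssim M_i+h/r^2$. Apply the maximal theorem. On the torus every $s>0$ is allowed, and the last term disappears.

(c) The means of $F$ over $B_r$ and $B_R$ differ by at most $C\int_{B_R}|\nabla F|/(r+|x|)$. Use the Cauchy–Schwarz and Poincaré inequalities.

(d) If $h(0)=0$, then (a) and (c) give $h\lesssim|x|^2\sqrt{\log(1/|x|)}$. The reciprocal of this function is not integrable. ∎

The domain need not be Lipschitz. However, $\nabla\eta\in L^p$ for all $p<\infty$. Vertical translation and mollification therefore give Green's formula
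$$\int_\Omega\nabla F=-\int F(x,\eta)\nabla\eta\,dx\qquad(F\in W^{1,q},\ q>1).$$
This justifies the integrations by parts below. It also shows that the extended $u$ is divergence-free and that $u'\in H^1$. If $\eta_t\in H^1$, then $u\in H^1_{\rm loc}$.

Define the column quantities
$$
Q=\int_0^\eta u'\,dz,\qquad G^2=\int_0^\eta|Du|^2dz,\qquad V^2=\int_0^\eta|u|^2dz,\qquad U=\sup_z|u|.
$$
They satisfy
$$
\eta_t=-\operatorname{div}Q,\qquad|\eta_t|\le U\le\eta^{1/2}G,\qquad V\le\eta^{1/2}U,\qquad|Q|\le\eta^{3/2}G.\tag{2.2}
$$

**Lemma 2.2.** *Let $O=\mathbb T^2$, or let $O=B_r$ with $\eta\lesssim r$ on $B_r$. Put $d^2=\int_O(G^2+|\nabla\eta_t|^2)$. Then $\|U\|_{L^4(O)}+\|V\|^2_{L^4(O)}\lesssim d$.*

*Proof.* Set $r=1$ in the first case. Take a cylinder $O\times(0,Cr)$ containing the fluid over $O$. On it, $\|Du\|_2\lesssim d$, $\|u\|_2\lesssim1$, and $u$ vanishes on the bottom. Sobolev's inequality gives
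$$\|U\|_4^4\le4\|u\|_6^3\|\partial_zu\|_2\lesssim d^4.$$
The function $\tilde V=(\int_0^{Cr}|u|^2dz)^{1/2}\ge V$ satisfies $\|\tilde V\|_2\lesssim1$ and $\|\nabla\tilde V\|_2+r^{-1}\|\tilde V\|_2\lesssim d$. Apply Ladyzhenskaya's inequality. ∎

For $h>0$ and $v:\mathbb T^2\times(0,1)\to\mathbb R^2$, extended by zero in its second variable, define
$$
\Psi(x,z)=\int_0^{z/h(x)}v(x,s)\,ds,\qquad \Pi_hv=(\partial_z\Psi,-\operatorname{div}\Psi).
$$
This field is divergence-free. Above the graph of $h$ it equals $\phi_v\mathbf e_3$, where $\phi_v=-\operatorname{div}\int_0^1v\,ds$. Let $\mathcal V$ be the space, with its natural norm, of all $v(x,s,t)$ such that
$$
v\in L^4_tH^2_xH^1_{0,s},\qquad v_t\in L^2_tH^1_xL^2_s,\qquad\phi_v\in L^2_tH^2,\qquad v(T)=0.
$$
Smooth functions supported in $0<s<1$ are dense in $\mathcal V$. So are smooth functions that are trigonometric polynomials in $x$ and polynomials in $s$. To see this, truncate the Fourier series in $x$ and the sine series in $s$, and approximate the finitely many remaining factors.

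**Lemma 2.3.** *Let $(u,\eta)$ have the regularity of a weak solution, with $\min\eta>0$ and $\nabla\eta_t\in L^2$. Then (1.4) holds for all test fields if and only if it holds for $\Phi=\Pi_\eta v$ for all $v\in\mathcal V$. It suffices to check a dense set of $v$.*

*Proof.* With constants depending on $\min\eta$, the chain rule gives
$$
\begin{aligned}
|D\Phi|&\lesssim(1+|\nabla\eta|^2+|\nabla^2\eta|)(|v|+|v_s|)+(1+|\nabla\eta|)|\nabla v|+\textstyle\int_0^1|\nabla^2v|,\\
|\Phi_t|&\lesssim(1+|\nabla\eta|)\big(|v_t|+|\eta_t|(|v|+|v_s|)\big)+|\eta_t||\nabla v|+|\nabla\eta_t||v|+\textstyle\int_0^1|\nabla v_t|.
\end{aligned}
$$
So $\|v\|_{\mathcal V}$ controls $\Phi$ in $L^\infty_tL^2$, $D\Phi$ in $L^4_tL^2$, and $\Phi_t$ in $L^1_tL^2$. Since $u\otimes u\in L^{4/3}_tL^2$, both sides of (1.4) are continuous on $\mathcal V$.

Every test field equals $\Pi_\eta v$ with $v=\eta\,\Phi'(x,\eta s,t)\in\mathcal V$. This proves one implication.

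For the converse, let $v\in\mathcal V$ be smooth. Suppose $h_n\to\eta$ uniformly and in $L^4_tH^2$, with $h_n$ bounded in $L^\infty_tH^2\cap H^1_tH^1$. The chain rule shows that, on bounded sets,
$$
\Pi_{h_n}v\to\Pi_\eta v\ \text{ in }L^\infty_tL^2\cap L^4_tH^1,\qquad\partial_t\Pi_{h_n}v\rightharpoonup\partial_t\Pi_\eta v\ \text{ in }L^2_tL^2.\tag{2.3}
$$
If $v$ is supported in $0<s<1$ and $h_n$ are mollifications of $\eta$, then $\Pi_{h_n}v$ is a test field for large $n$. Pass to the limit and use density. ∎

## 3. The entropy balance

In this section $(u,\eta)$ is a weak solution of the $\alpha$-system, of size at most $A$, with no contact on $[0,T]$.

### 3.1 Testing with a flux

For a smooth $J(x,t)\in\mathbb R^2$, take $w=\Pi_\eta(6s(1-s)J)$. Thus $\Psi=(3s^2-2s^3)J$ with $s=z/\eta$, and $\phi=-\operatorname{div}J$. We have
$$\partial_z^2w'=-12J/\eta^3,\qquad \partial_zu_3\,\partial_zw_3=\operatorname{div}u'\operatorname{div}w',\qquad \Psi_t|_{z=\eta}=J_t.$$
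Since $u'=0$ on $\partial\Omega$, integration by parts gives
$$
\begin{aligned}
-\int_\Omega Du:Dw&=-12\int\frac{Q\cdot J}{\eta^3}+\int_\Omega\big(u'\cdot(\Delta w'+\nabla\operatorname{div}w')-\nabla u_3\cdot\nabla w_3\big),\\
\int_\Omega u\cdot w_t&=\int_\Omega(u'\cdot w'_t+\nabla u_3\cdot\Psi_t)+\int\eta_t\nabla\eta\cdot J_t,\\
\int_\Omega u\otimes u:Dw&=-\int_\Omega(u\cdot D)u\cdot w+\int\eta_t^2\phi .
\end{aligned}
$$
Let $\mathcal R$ be the sum of the three right-hand sides, omitting the term containing $Q$. Put $P=\langle u,w\rangle_\eta$. By Lemma 2.3, in distributions in time,
$$
\begin{aligned}
\dot P+12\int\frac{Q\cdot J}{\eta^3}={}&\int\Delta\eta\,\Delta\operatorname{div}J+\int(\nu\nabla\eta_t+\mathbf g)\cdot\nabla\operatorname{div}J+\int\nabla\eta_t\cdot J_t\\
&-3\alpha\int\eta^{-4}\nabla\eta\cdot J+\int_\Omega f\cdot w+\mathcal R .
\end{aligned}\tag{3.1}
$$
Set
$$J_1=|\nabla J|+\frac{|\nabla\eta||J|}\eta,\qquad J_2=|\nabla^2J|+\frac{|\nabla\eta|J_1+|\nabla^2\eta||J|}\eta.$$
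Direct differentiation gives
$$
|w'|\lesssim\frac{|J|}\eta,\quad|w_3|\lesssim J_1,\quad\eta|\nabla^2w'|+|\nabla w_3|\lesssim J_2,\quad\eta|w'_t|+|\Psi_t|\lesssim|J_t|+\frac{U|J|}\eta .
$$
Integrating in $z$ and using (2.2), we obtain
$$
\begin{aligned}
|\mathcal R|&\lesssim\int\Big(\eta^{1/2}G(J_2+|J_t|)+\eta^{-1/2}UG|J|+(VG+U^2)J_1+U|\nabla\eta||J_t|\Big),\\
\|w\|^2_{L^2(\Omega)}&\lesssim\int\big(|J|^2/\eta+\eta J_1^2\big).
\end{aligned}\tag{3.2}
$$

**Lemma 3.1.** *We have $\eta\in L^2_tH^3$. Identity (3.1) holds for every $J\in X:=L^2_tH^2\cap H^1_tL^2$, with its first term on the right read as $-\int\nabla\Delta\eta\cdot\nabla\operatorname{div}J$.*

*Proof.* In this proof constants may depend on $\min\eta$ and $T$. We have $X\subset L^\infty_tH^1\cap L^4_tW^{1,4}$. Hence $\|J\|_X$ controls $J_1$ in $L^\infty_tL^2\cap L^4_tL^4$ and $J_2$ in $L^2_tL^2$. By Lemma 2.2, $U\in L^2_tL^4$ and $V\in L^4_tL^4$.

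By (3.2), $\|J\|_X$ therefore controls $P$ in $L^\infty_t$. It controls every other term of (3.1), except the bending term, in $L^1_t$.

Take $J=\nabla S_n\eta$, where $S_n$ is Fourier truncation; Lemma 2.3 allows this. Then
$$\|\nabla^3S_n\eta\|^2_{L^2_tL^2}\lesssim\|J\|_X\lesssim1+\|\nabla^3S_n\eta\|_{L^2_tL^2}.$$
Let $n\to\infty$. The second assertion follows by density. ∎

The next bound is independent of $\min\eta$.

**Lemma 3.2.** *Let $O$ and $d$ be as in Lemma 2.2, and let $J$ vanish outside $O$. Suppose a function $k$ and a number $N$ satisfy, on $O$,*
$$
|\nabla^2\eta|+|\nabla J|+\frac{|\nabla\eta|^2+|J|^2}\eta\lesssim k,\qquad\|k\|_2\lesssim\min(1,N),\qquad\|k\|_4^2+\|\nabla^2J\|_2\lesssim N.
$$
*Then $|\mathcal R|\lesssim d\,(d+N+\|J_t\|_2)$.*

*Proof.* We have $J_1\lesssim k$ and $\eta^{1/2}J_2\lesssim|\nabla^2J|+k^{3/2}$. So (3.2) gives
$$
|\mathcal R|\lesssim\int_O\Big(G(|\nabla^2J|+|J_t|)+Gk^{3/2}+Uk^{1/2}(G+|J_t|)+VGk+U^2k\Big).
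$$
Use Hölder's inequality, Lemma 2.2, and $\|k\|_3^3\le\|k\|_2\|k\|_4^2\lesssim N^2$. The five terms are bounded respectively by
$$d(N+\|J_t\|_2),\qquad dN,\qquad d(d+\|J_t\|_2),\qquad d^{3/2}N^{1/2},\qquad d^2.\qquad∎$$

For a smooth function $\chi(x)$, choose
$$
J=\chi\nabla\eta-\tfrac12\eta\nabla\chi=-\tfrac12\eta^3\nabla(\chi\eta^{-2})\in X.\tag{3.3}
$$
Since $\eta_t=-\operatorname{div}Q$,
$$
12\int\frac{Q\cdot J}{\eta^3}=6\frac d{dt}\int\frac\chi\eta .\tag{3.4}
$$

### 3.2 Proof of Theorem A

Take $\chi=1$, $k=|\nabla^2\eta|+|\nabla\eta|^2/\eta$, and $N=\|\nabla^3\eta\|_2$. Lemma 3.2 applies by Lemma 2.1(b) and the Poincaré and Ladyzhenskaya inequalities. Also $\|w\|_{L^2(\Omega)}+|P|\lesssim1$. Thus (3.1) and (3.4) give
$$
\frac d{dt}\Big(P+6\int\frac1\eta\Big)+N^2+3\alpha\int\frac{|\nabla\eta|^2}{\eta^4}\lesssim d^2+(d+\|\mathbf g\|_2)N+\|f\|_2 .
$$
Absorb $N$ and integrate. With
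$$\Theta=G^2+|\nabla\eta_t|^2+|\nabla^3\eta|^2+|\mathbf g|^2+\alpha\eta^{-4}|\nabla\eta|^2,$$
the result is
$$
\sup_t\int\frac1\eta+\int_0^T\!\!\int\Theta\le C(A).\tag{3.5}
$$
If contact is excluded only on $[0,T)$, apply this on $[0,T']$ and let $T'\uparrow T$, using Fatou's lemma. Finally, if $\|\eta(t)\|_{H^3}$ is bounded along a sequence $t\uparrow T$, then $\eta(T)\in H^3$. Lemma 2.1(d) then gives $\min\eta(T)>0$. ∎

### 3.3 The local balance

Fix a smooth $\chi$ with $1_{B_{1/2}}\le\chi\le1_{B_1}$. For $r\le1/8$ define the following functions of time:
$$
Y_r=\int\frac{\chi(x/r)}\eta,\qquad m=r^{-2}\inf_{B_r}\eta,\qquad b=\|\nabla^2\eta\|_{L^2(B_{2r})}+rm,\qquad e=\int_{B_{2r}}\Theta .
$$

**Lemma 3.3.** *There is an absolutely continuous function $Z$ with the following property. At almost every time at which $rm\le K$, with constants depending on $A$ and $K$,*
$$
|Z-6Y_r|\lesssim rb\sqrt e,\qquad
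|\dot Z|\lesssim e+\frac{\sqrt e}r\big(b+\|\eta_t\|_{L^2(B_r)}\big)+\sqrt{rb}\,\|f\|_2+\frac\alpha{r^2}\int\eta^{-2}.
$$

*Proof.* Use (3.3) with the cutoff $\chi(x/r)$, and put $Z=P+6Y_r$. At the times considered, $b\lesssim1$. By Lemma 2.1(a), $\sup_{B_r}\eta\lesssim rb\lesssim r$. On $O=B_r$ set
$$k=|\nabla^2\eta|+\frac{|\nabla\eta|^2}\eta+\frac\eta{r^2},\qquad N=\sqrt e+\frac br.$$
Then
$$
|\nabla J|+\frac{|J|}r+\frac{|J|^2}\eta\lesssim k,\qquad|\nabla^2J|\lesssim|\nabla^3\eta|+\frac kr,\qquad|J_t|\lesssim|\nabla\eta_t|+\frac{|\eta_t|}r .
$$
Lemma 2.1(b) and Ladyzhenskaya's inequality give $\|k\|_2\lesssim b$ and $\|k\|_4^2\lesssim bN$. So Lemma 3.2 applies. It follows that $\mathcal R$ and the first three terms on the right of (3.1) are $O(\sqrt e\,(N+\|J_t\|_2))$.

The $\alpha$-term is $O(e+\alpha r^{-2}\int\eta^{-2})$ by Young's inequality. By (3.2), $\|w\|_{L^2(\Omega)}^2\lesssim\int_{B_r}(k+rk^2)\lesssim rb$. This proves the bound on $\dot Z$.

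Since $\int\eta_t\phi=\int\nabla\eta_t\cdot J$, we also have
$$|P|\lesssim\int_{B_r}\big((|\nabla\eta_t|+U)|J|+\eta UJ_1\big)\lesssim r\sqrt e\,\|k\|_2\lesssim rb\sqrt e.\qquad∎$$

## 4. The dimension of the contact set

We prove Theorem B(2). Let $(u,\eta)$ be admissible, with approximations $(u^n,\eta^n)$. Estimate (1.5) passes to the limit by lower semicontinuity. By Lemma 2.1(d), $\min\eta(t)>0$ for a.e. $t$. Dominated convergence then gives
$$
\omega_n:=\alpha_n\int_0^T\!\!\int(\eta^n)^{-2}\to0.\tag{4.1}
$$
By (3.5), a subsequence of the measures $\Theta^n\,dx\,dt$ converges weakly to a finite measure $\mu$ on $\mathbb T^2\times[0,T]$.

**Proposition 4.1.** *Let $t_0>0$ and $0<\varepsilon<1/3$. If*
$$
\mu\big(\overline{B_R(x_0)}\times[t_0-R^2,t_0]\big)\le R^{2/3+2\varepsilon}\quad\text{for all sufficiently small }R,\tag{4.2}
$$
*then $\eta(x_0,t_0)>0$.*

This implies the dimension bound. Each point of $\Sigma$ is the centre of arbitrarily small parabolic balls, of radius $R$ say, whose $\mu$-measure is at least $cR^{2/3+2\varepsilon}$. By Vitali's covering lemma, $\Sigma$ has finite parabolic Hausdorff measure in dimension $2/3+2\varepsilon$. Let $\varepsilon\to0$.

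*Proof of Proposition 4.1.* Move $(x_0,t_0)$ to $(0,0)$, and suppose that $\eta(0,0)=0$. We work with the approximations and drop the superscript $n$. All statements are for sufficiently small $R$ and for $n\ge n(R)$. Constants are independent of $R$, $n$ and the radius $r$ below. Set
$$
I_R=(-R^2,0),\qquad\lambda=R^{-2/3+\varepsilon},\qquad e_R(t)=\lambda^2+\int_{B_R}\Theta .
$$
By (4.2), $\int_{I_R}e_R\lesssim R^2\lambda^2$.

**Step 1: bounds at scale $R$.** We claim that
$$
\sup_{I_R}\|\nabla^2\eta\|_{L^2(B_{2R})}\lesssim R\lambda,\qquad\sup_{B_R\times I_R}\eta\lesssim R^2\lambda.\tag{4.3}
$$
We also claim that, for $r\le R/4$, $\ell=\log(1/r)$ and a.e. $t\in I_R$,
$$
\|\nabla^2\eta\|_{L^2(B_{2r})}+\|\eta_t\|_{L^2(B_r)}\lesssim r\sqrt{\ell\,e_R}.\tag{4.4}
$$

Apply the embedding $L^2_tH^2\cap H^1_tL^2\subset C_tH^1$ to $\nabla\eta$ minus a time-independent affine function. By Poincaré's inequality and scaling, there is a constant matrix $\Gamma_R$ with
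$$
\sup_{I_R}\|\nabla^2\eta-\Gamma_R\|^2_{L^2(B_R)}\lesssim\int_{I_R}\!\int_{B_R}\big(|\nabla\eta_t|^2+|\nabla^3\eta|^2\big)\lesssim R^2\lambda^2.
$$
Hence $|\Gamma_R-\Gamma_{2R}|\lesssim\lambda$. Summing over the finitely many dyadic scales between $R$ and a fixed radius gives $|\Gamma_R|\lesssim\lambda$. This proves the first bound in (4.3).

Let $\zeta$ be a smooth probability density in $B_R$ with $|\nabla\zeta|\lesssim R^{-3}$. Put $a(t)=R^2\lambda+\int\zeta\eta$. By Lemma 2.1(a), $\sup_{B_R}\eta\lesssim a$. Since $\eta^n(0,0)\to0$, the same lemma gives $a(0)\lesssim R^2\lambda$. By (2.2),
$$|\dot a|=\Big|\int Q\cdot\nabla\zeta\Big|\lesssim R^{-2}a^{3/2}\sqrt{e_R}.$$
So $a^{-1/2}$ varies by at most $C\lambda$ on $I_R$, whereas $a(0)^{-1/2}\gtrsim\lambda R^{-3\varepsilon/2}$. Thus $a\lesssim R^2\lambda$ on $I_R$, which completes (4.3).

It follows that $|\dot a|\lesssim R^{3\varepsilon/2}\sqrt{e_R}$. Poincaré's inequality gives $\|\eta_t\|_{L^2(B_R)}\lesssim R\sqrt{e_R}$. Now (4.4) follows from Lemma 2.1(c).

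**Step 2: the local entropy is nearly constant.** Call $t\in I_R$ *$R$-good* if $e_R(t)\le R^{-4/3+\varepsilon}$. We always discard the null sets of times on which the preceding estimates fail. The times in $I_R$ that are not good have measure $O(R^{2+\varepsilon})$.

Put $y(r)=R^{2/3}\sqrt{\log(1/r)}$. We claim the following.

> Let $r\le R/4$ be rational, with $\omega_n\le r^2R$. If $t,t'$ are $R$-good and $2y(r)\le Y_r(t)\le3y(r)$, then $Y_r(t')\le4y(r)$.

Write $y=y(r)$. Divide $I_R$ into equal intervals of length between $r^2$ and $2r^2$. In each, choose a time at which $e_R$ is at most its mean over that interval. Let $\tau_0=t,\tau_1,\dots,\tau_{i_*}=t'$ run monotonically through the chosen times between $t$ and $t'$.

Let $I^i$ be the interval with endpoints $\tau_i,\tau_{i+1}$, and set
$$M_i=r^2e_R(\tau_i)+r^2e_R(\tau_{i+1})+\int_{I^i}e_R.$$
Then
$$|I^i|\le4r^2,\qquad i_*\lesssim R^2/r^2,\qquad\sum_iM_i\lesssim R^{2/3+\varepsilon}.$$

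Suppose that $Y_r(\tau_i)\ge y$. Since $Y_r\le\pi/m$, we have $m(\tau_i)\le\pi/y$. By (2.1), $rm\lesssim r/y+1\lesssim1$ throughout $I^i$. So Lemma 3.3 applies there with a fixed $K$.

We need a better bound on $m$. The infimum of $\eta$ over $B_r$ is at most its mean. Therefore Lemma 2.1(a) and (4.4) give, on $I^i$,
$$
m\lesssim r^{-2}\sup_{B_r}\eta(\tau_i)+r^{-3}\int_{I^i}\|\eta_t\|_{L^2(B_r)}\lesssim\frac1y+\frac{\sqrt{\ell M_i}}r .
$$
Moreover, $b/r\lesssim m+\sqrt{\ell e_R}$ by (4.4), and $rb\lesssim R^2\lambda$ by (4.3). Each of
$$\int_{I^i}\sqrt{e_R},\qquad r^2\sqrt{e_R(\tau_i)},\qquad r^2\sqrt{e_R(\tau_{i+1})}$$
is $O(r\sqrt{M_i})$. The two bounds of Lemma 3.3 now give
$$
|Y_r(\tau_{i+1})-Y_r(\tau_i)|\lesssim\sqrt\ell\,M_i+\frac{r\sqrt{M_i}}y+\int_{I^i}\Big(R^{2/3+\varepsilon/2}\|f\|_2+\frac{\alpha}{r^2}\int\eta^{-2}\Big).
$$
By Cauchy–Schwarz, the sum of the right-hand sides over all $i$ is at most
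$$
C\Big(\sqrt\ell\,R^{2/3+\varepsilon}+\frac{R^{4/3+\varepsilon/2}}y+R^{2/3+\varepsilon/2}+R\Big)\le CR^{\varepsilon/2}y\le y .
$$
By induction, $y\le Y_r(\tau_i)\le4y$ for every $i$. This proves the claim.

**Step 3: the gap at two good times.** Put $\theta=\varepsilon/8$ and $\Lambda(t)=\log(1/\eta(0,t))$. By (4.3),
$$\Lambda(t)\ge\log(1/R)\quad\text{on }I_R.\tag{4.5}$$
We claim that if $t,t'$ are $R$-good and $\omega_n\le\exp(-3\Lambda(t))$, then
$$\Lambda(t')\le(1+\theta)\Lambda(t).\tag{4.6}$$

At a good time, Lemma 2.1(a) and (4.4) give
$$
\sup_{B_\rho}\eta\le3\inf_{B_\rho}\eta+C\rho^2\sqrt{\log(1/\rho)}\,R^{-2/3+\varepsilon/2}\qquad(\rho\le R/4).\tag{4.7}
$$
Write $\Lambda=\Lambda(t)$ and $\delta=\eta(0,t)$. Define $\rho_1^2=\delta R^{2/3}/\Lambda$. By (4.3) and (4.5), $\exp(-\Lambda)\le\rho_1<R/4$.

By (4.7), $\eta(t)\ge\delta/6$ on $B_{\rho_1}$. Hence $Y_{\rho_1}(t)\le CR^{2/3}/\Lambda<2y(\rho_1)$. On the other hand, (4.3) gives $Y_{R/4}(t)\ge cR^{2/3-\varepsilon}>3y(R/4)$. By continuity, some rational $r\in(\rho_1,R/4)$ satisfies the hypotheses of Step 2. Therefore
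$$Y_r(t')\le4R^{2/3}\sqrt\Lambda.\tag{4.8}$$

Put $\rho_2=r\exp(-\theta\Lambda/4)$, and suppose that $\eta(0,t')\le\rho_2^2R^{-2/3}$. Then (4.7) gives
$$\eta(x,t')\lesssim|x|^2R^{-2/3}\big(1+R^{\varepsilon/2}\sqrt\Lambda\big)\qquad(\rho_2\le|x|\le r/2).$$
Integrating the reciprocal over this annulus yields
$$Y_r(t')\gtrsim\frac{\theta R^{2/3}\sqrt\Lambda}{\Lambda^{-1/2}+R^{\varepsilon/2}}.$$
By (4.5), this contradicts (4.8) for small $R$. Consequently
$$\eta(0,t')>\rho_2^2R^{-2/3}\ge\frac\delta\Lambda\exp(-\theta\Lambda/2)\ge\exp(-(1+\theta)\Lambda),$$
which is (4.6).

**Step 4: iteration.** Fix a small $R_0$ and set $R_{j+1}=R_j^{1+2\theta}$. Then $|I_{R_{j+1}}|=R_j^{2+\varepsilon/2}$, which is much larger than $R_j^{2+\varepsilon}$.

Fix $j_*$ and take $n$ large. For $0\le j\le j_*$ we can choose $t_j$ that is $R_j$-good and, if $j\ge1$, also $R_{j-1}$-good.

By (4.7) at scale $R_0$ and the bound $\int\eta^{-1}\le C$, we have $\Lambda(t_0)\le C_0$. Here $C_0$ is independent of $n$ and $j_*$, because $|x|^{-2}(\log(1/|x|))^{-1/2}$ is not integrable near $0$.

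By (4.1), we may assume $\omega_n\le\exp(-3C_0(1+\theta)^{j_*})$. Iterating (4.6) and using (4.5), we get
$$(1+2\theta)^{j_*}\log(1/R_0)\le\Lambda(t_{j_*})\le(1+\theta)^{j_*}C_0.$$
This is false for large $j_*$. ∎

## 5. Global existence

### 5.1 Compactness

Let $\mathcal B=\mathbb T^2\times(0,z_*)$, where $z_*-1$ exceeds all heights under consideration.

**Lemma 5.1.** *Let $u^n(t)\in K(\eta^n(t))$, with energy and $\int_0^T\|Du^n\|^2_{L^2(\Omega^n)}$ uniformly bounded. Suppose that $\eta^n\to\eta$ uniformly, $\eta>0$ a.e., and $u^n\rightharpoonup u$ in $L^2(\mathcal B\times(0,T))$. Suppose also that, for each test field $\Phi$ of $\eta$, the functions $\langle u^n,\Phi\rangle_{\eta^n}$ are precompact in $L^1(0,T)$. Then $u^n\to u$ strongly.*

*Proof.* We first prove two facts at a fixed time $t$ for which $h=\eta(t)>0$ a.e.

*(i) A subsequence with $\|Du^n(t)\|_{L^2(\Omega^n)}$ bounded is precompact in $L^2(\mathcal B)$, and its limit points lie in $K(h)$.*

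Choose a smooth $\tilde h$ with $h-2\delta<\tilde h<h-\delta$. The fields $u^n(x,\min(z,\tilde h(x)))$ are precompact, by Rellich's theorem and compactness of the trace. For large $n$ they differ from $u^n$ by at most $\sqrt{3\delta}\,G^n$. Let $\delta\to0$. The boundary conditions pass to the limit because $\partial_zu^n$ is bounded in $L^2$.

*(ii) Time-independent test fields for $h$ are $L^2$-dense in $K(h)$.*

Write $a\in K(h)$ as $(\partial_z\Psi,-\operatorname{div}\Psi)$ with $\Psi=\int_0^za'$. Multiply $\Psi$ by a smooth function of $h/\delta$ that vanishes for $h\le\delta$ and equals $1$ for $h\ge2\delta$. This changes $a$ by at most
$$C\big(|a|+|\nabla h|\sup\nolimits_z|a'|\big)1_{\{h\le2\delta\}}.$$
As in Lemma 2.2, $a'\in H^1$ implies $\sup_z|a'|\in L^4$. So the change tends to zero in $L^2$.

Next, following [8], replace $\Psi(x,z)$ by $\Psi(x,(1+\kappa)z-\kappa\delta/2)$ with $\kappa>0$ small. The new potential vanishes near $\{z\le0\}$ and is independent of $z$ near $\{z\ge h\}$. Mollifying it proves (ii).

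Now take a countable uniformly dense family of test fields. Along a subsequence, $\langle u^n,\Phi\rangle_{\eta^n}\to\langle u,\Phi\rangle_\eta$ at a.e. time, for every member of the family. By weak convergence, $u(t)\in K(\eta(t))$ for a.e. $t$. By (ii), at such times every limit point in (i) equals $u(t)$.

For each $M$, dominated convergence now gives
$$\int_0^T\|u^n-u\|^2_{L^2(\mathcal B)}\,1_{\{\|Du^n\|_{L^2(\Omega^n)}\le M\}}\,dt\to0.$$
The omitted times have measure $O(M^{-2})$, and the integrand is bounded. ∎

### 5.2 The $\alpha$-system

Let $\nu,\alpha>0$. Let $\mathcal V_n$ be the space of functions $s(1-s)\sum_{j\le n}s^jJ^{(j)}(x)$, where the $J^{(j)}$ are $\mathbb R^2$-valued trigonometric polynomials of degree at most $n$. We seek $v(t)\in\mathcal V_n$ and $\eta(t)$ such that, with $u=\Pi_\eta v$,
$$
\eta_t=\phi_v,\qquad\frac d{dt}\langle u,\Phi\rangle_\eta=\mathcal F(\Phi)+\alpha\int\eta^{-3}\phi\quad\text{for all }\Phi=\Pi_\eta\tilde v,\ \tilde v\in\mathcal V_n.\tag{5.1}
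$$
Take $\eta(0)=S_n\eta_0$, which is positive for large $n$. Take $u(0)$ to be the orthogonal projection of $(u_0,\eta_1)$, with $u_0$ extended by zero.

While $\eta>0$, this is a Carathéodory system of ordinary differential equations with a positive definite mass matrix. By linearity, (5.1) also holds for time-dependent $\tilde v$. Taking $\Phi=u$ and using Reynolds' transport formula gives
$$
\frac d{dt}\Big(E+\frac\alpha2\int\eta^{-2}\Big)+\|Du\|^2_{L^2(\Omega)}+\nu\|\nabla\eta_t\|_2^2=\int_\Omega f\cdot u+\langle g,\eta_t\rangle.\tag{5.2}
$$
Hence the size on $[0,T]$ is bounded independently of $n$ and $\alpha$.

By Lemma 2.1(a), $\eta\le3\min\eta+C|x-x_0|$ near a minimum point $x_0$. The bound on $\alpha\int\eta^{-2}$ therefore forces $\eta\ge c(\alpha,T)>0$. So the Galerkin solution is global.

Since $6s(1-s)\nabla\eta\in\mathcal V_n$, identity (3.1) holds for the Galerkin solution with $J=\nabla\eta$. Section 3.2 then gives (3.5), uniformly in $n$ and $\alpha$. Along a subsequence, $\eta^n\to\eta$ uniformly and, by interpolation, in $L^4_tH^2$. Thus (2.3) applies with $h_n=\eta^n$.

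Let $\tilde v\in\mathcal V$ be smooth with values in a fixed $\mathcal V_j$. By (5.1), $\langle u^n,\Pi_{\eta^n}\tilde v\rangle_{\eta^n}$ is bounded in $W^{1,1}(0,T)$. The fields $\Pi_\eta\tilde v$ approximate every test field in $L^\infty_tL^2$. So Lemma 5.1 applies, and $u^n\to u$ strongly in $L^2$.

With (2.3), this allows passage to the limit in (5.1). For the convective term, use that $u^n\otimes u^n$ is bounded in $L^{4/3}_tL^2$. By Lemma 2.3 and a diagonal argument in $T$, we obtain a global contact-free weak solution of the $\alpha$-system. It satisfies the integrated form of (5.2) as an inequality.

### 5.3 Proof of Theorem B(1) and B(3)

Let $\alpha\to0$. Along a subsequence the heights converge uniformly on each $[0,T]$. By (3.5), the limit is positive a.e.

A test field $\Phi$ for the limit is also a test field for the approximations when $\alpha$ is small. Since $\phi$ vanishes near $\Sigma$, the term $\alpha\eta^{-3}\phi$ tends to zero uniformly. The weak formulation bounds the pairings in Lemma 5.1 in $W^{1,1}(0,T)$. So the velocities converge strongly, and (1.4) passes to the limit. Lower semicontinuity gives (1.3). The limit is admissible by construction.

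If $f=g=0$, the size is bounded independently of $T$. By (2.2) and Poincaré's inequality, $E\lesssim\int\Theta$. Hence $\int_0^\infty E\le C$ for the Galerkin solutions. By the monotonicity in (5.2),
$$E(t)\le\frac Ct+\frac\alpha{2t}\int_0^t\!\!\int\eta^{-2}.$$
Pass to both limits, using (4.1), to get $E(t)\le C/t$. Therefore $\|\eta(t)-\int\eta_0\|_\infty\le Ct^{-1/2}$, and there is no contact for large $t$. ∎

### 5.4 Proof of Theorem D

Take the solutions of Section 5.2 with $\nu=\alpha=1/n$. Because $g\in L^2_tL^2$, the energy and $\int_0^T\|G\|_2^2$ are bounded uniformly in $n$. By (2.2) and Lemma 2.1(b),
$$
\Big|\frac d{dt}\int\log\eta\Big|=\Big|\int\frac{Q\cdot\nabla\eta}{\eta^2}\Big|\le\|G\|_2\Big(\int\frac{|\nabla\eta|^2}\eta\Big)^{1/2}\lesssim\|G\|_2,
$$
with a constant depending only on the energy. The heights are bounded above. By Fatou's lemma, their uniform limit satisfies $\log\eta(t)\in L^1$ for every $t$.

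Lemma 5.1 requires no bound on $\nabla\eta_t$. We can therefore pass to the limit exactly as in Section 5.3. ∎

## 6. Solutions with contact: proof of Theorem C

Fix $\beta\in[4/3,2)$. Let $\rho(t)$ be a regularized distance to $\mathcal T$. It is comparable to $\operatorname{dist}(t,\mathcal T)$, is smooth off $\mathcal T$, and satisfies $|\dot\rho|+\rho|\ddot\rho|\lesssim1$. The assumption on the box dimension gives
$$\int_0^T\rho^{-\gamma}\,dt<\infty\quad\text{for some }\gamma>2/3.\tag{6.1}$$
Put $\sigma=\rho^{1/(6-3\beta)}$, scaling $\rho$ so that $\sigma\le1/8$. Then
$$
\sigma^2\le\rho,\qquad\sigma^{\beta-2}=\rho^{-1/3},\qquad|\dot\sigma|\lesssim\sigma/\rho,\qquad|\ddot\sigma|\lesssim\sigma/\rho^2.\tag{6.2}
$$

**The plate.** Let $h_0$ equal $|x|^\beta$ on $B_{1/4}$ and be smooth and positive on $\mathbb T^2\setminus\{0\}$. Choose a smooth positive radial $h_1$ on $\mathbb R^2$ such that $F(\xi)=h_1(\xi)-|\xi|^\beta$ is supported in $B_{1/2}$ and has integral zero. Define
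$$\eta(x,t)=h_0(x)+\sigma^\beta F(x/\sigma)\quad(t\notin\mathcal T),\qquad\eta(\cdot,t)=h_0\quad(t\in\mathcal T).$$
On $B_\sigma$ we have $\eta=\sigma^\beta h_1(x/\sigma)$. Thus $\Sigma=\{0\}\times\mathcal T$. Moreover, $\eta\in L^\infty_tH^s$ for every $s<1+\beta$, and $\|\nabla^3\eta\|_2\lesssim\sigma^{\beta-2}$.

**The fluid.** The function $\beta F-\xi\cdot\nabla F=\beta h_1-\xi\cdot\nabla h_1$ is smooth, radial and compactly supported, and has integral zero. It therefore equals $-\operatorname{div}\hat Q$ for a smooth radial vector field $\hat Q$ supported in $B_{1/2}$. Set
$$Q=\dot\sigma\sigma^\beta\hat Q(x/\sigma),\qquad u=\Pi_\eta\big(6s(1-s)Q\big).$$
Then $\eta_t=-\operatorname{div}Q$. So $u$ is divergence-free and satisfies the boundary conditions. It is supported over $B_\sigma$ and has the form
$$u=\dot\sigma\,\big(\hat u',\ \sigma^{\beta-1}\hat u_3\big)(x/\sigma,z/\sigma^\beta)\tag{6.3}$$
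with fixed smooth profiles.

By radial symmetry there is a function $p_0(x,t)$, supported in $B_\sigma$, with $\nabla p_0=-12Q/\eta^3=\partial_z^2u'$. It satisfies $|p_0|\lesssim\sigma^{2-2\beta}/\rho=\sigma^{\beta-4}$. Take $p=p_0+\partial_zu_3$.

**The loads.** For $t\notin\mathcal T$, system (1.1) holds with
$$
\begin{aligned}
f&=u_t+(u\cdot D)u-\Delta u+(\nabla\partial_zu_3,0),\\
g&=\Delta^2\eta+\eta_{tt}-\nu\Delta\eta_t-p_0-\nabla\eta\cdot\nabla u_3|_{z=\eta}.
\end{aligned}
$$
By (6.2) and (6.3), $|f|\lesssim(\sigma\rho)^{-1}$, and $f$ is supported in a set of volume $O(\sigma^{2+\beta})$. The function $g-\Delta^2\eta$ is supported in $B_\sigma$ and is $O(\sigma^{\beta-4})$. Using Lemma 2.1(c) for the $H^{-1}$ norm, we find
$$
\|f\|_2\lesssim\frac{\sigma^{\beta/2}}\rho\le\rho^{-2/3},\qquad\|g\|^2_{H^{-1}}\lesssim\rho^{-2/3}\log\frac1\sigma,\qquad\|g\|_2\lesssim\sigma^{\beta-3}.
$$
In the same way,
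$$
E\lesssim1+\frac{\sigma^{4+\beta}+\sigma^{2+2\beta}}{\rho^2}\lesssim1,\qquad\|Du\|^2_{L^2(\Omega)}+\|\nabla\eta_t\|_2^2\lesssim\frac{\sigma^{4-\beta}+\sigma^{2\beta}}{\rho^2}\lesssim\rho^{-2/3}.
$$
By (6.1), the loads satisfy (1.2) and the size is finite.

**Passing through the contact times.** Choose a smooth function $\vartheta(s)\ge s$ that equals $2$ on $[0,1]$ and equals $s$ for $s\ge3$. Repeat the construction with $\rho_n=\vartheta(n\rho)/n\ge\rho$. These functions are smooth and positive, and $|\dot\rho_n|+\rho_n|\ddot\rho_n|\lesssim1$ uniformly in $n$.

We obtain smooth contact-free solutions obeying the same integrable bounds. Their heights converge uniformly to $\eta$. At each $t\notin\mathcal T$, these solutions and their loads agree with $(u,\eta,f,g)$ for large $n$. By dominated convergence, $(u,\eta)$ satisfies (1.4) and the energy equality. It is admissible, and its initial data are smooth because $0\notin\mathcal T$.

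Taking $\beta>s-1$ gives $\eta\in L^\infty_tH^s$. Taking $\beta=4/3$ and $\mathcal T=\{t_0\}$ gives $\|f\|_2+\|g\|_2\lesssim|t-t_0|^{-5/6}$, which lies in $L^q$ for $q<6/5$. ∎
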